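# No finite set of boundary measurements determines a smooth inclusion, or even its size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a body in $\mathbb R^d$, $d\ge2$, a conductivity contrast, and any finite set of boundary voltages or currents. We construct arbitrarily many smooth inclusions, each diffeomorphic to a ball and with pairwise different volumes, that give exactly the same responses on the whole boundary. This answers negatively the uniqueness question for the inverse conductivity problem with one measurement, and Alessandrini's inclusion problem with finite data.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain and let $k>0$, $k\ne1$, be known. For $D\Subset\Omega$, let $\Lambda_D$ be the Dirichlet-to-Neumann map of
$$\operatorname{div}\big((1+(k-1)\chi_D)\nabla u\big)=0 .$$
Isakov [14] proved that the full map $\Lambda_D$ determines an inclusion with connected complement. It is a long-standing question whether one pair $(f,\Lambda_Df)$, or finitely many well chosen pairs, suffice.

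Morassi, Rosset, Sincich and Vessella [20] call this uniqueness question the first one to be asked about an inclusion in a nanoplate. They note that it is unresolved even for the equation above, and they estimate $|D|$ instead, following [5, 16]. Alessandrini [2, Problem 3.2] asks whether a smooth simply connected planar inclusion is determined by two voltages that map $\partial\Omega$ homeomorphically onto a convex curve. The one-measurement problem is still described as open in [24].

**Previous results.** Uniqueness from one or two measurements is known for convex polyhedra [7, 10], polygons [23] and balls [15]. In the plane there is local uniqueness [4], and there are results for boundaries with points of high curvature [18]. Non-uniqueness is known to force analyticity of part of the boundary [3]. Harrach [12] recently proved that one generic current determines every piecewise polynomial conductivity on a polyhedral subdivision, hence every polyhedral inclusion. See [1] for other finite-dimensional classes.

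In the negative direction, a disc and a concentric annulus can give the same response to one input, which is why cavities are excluded. Sakai [22] found distinct Jordan domains with equal harmonic moments, a counterexample for the linear inverse problem of potential theory. The constructions in [9] and [21] concern general conductivities, with finitely many point electrodes and with merely measurable coefficients respectively. I know of no earlier counterexample for smooth inclusions without cavities.

**Theorem.** *Let $d\ge2$, let $\Omega$ and $k$ be as above, and let $f_1,\dots,f_N\in H^{1/2}(\partial\Omega)$ be arbitrary. For every $m\geq 2$ there are domains $D_1,\dots,D_m\Subset\Omega$ such that:*

1. *each $D_\ell$ has $C^\infty$ boundary, and $\overline{D_\ell}$ is diffeomorphic to a closed ball;*
2. *$|D_1|<|D_2|<\dots<|D_m|$;*
3. *$\Lambda_{D_1}f_i=\dots=\Lambda_{D_m}f_i$ on $\partial\Omega$ for $i=1,\dots,N$.*

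*The same holds if finitely many currents are prescribed and the voltages are measured. The inclusions can be placed in any given ball in $\Omega$.*

Thus Alessandrini's problem has a negative answer for every choice of data, and Harrach's theorem does not extend from polyhedral to smooth inclusions. Size estimates cannot be improved to an exact determination of the volume by adding finitely many measurements.

Our inclusions depend on the data and are far from convex. We make no claim about convex inclusions or about the higher-order plate equations.

**Plan.** A *stack* is a family of nested, nearly spherical shells. By deforming its interfaces we can cancel any small source inside it, for all $N$ inputs at once, up to finitely many conditions (§4). An adjustable core takes care of those conditions (§5).

To make a stack into a topological ball we must drill through it. This creates an error that the stack itself cannot cancel. We therefore give the $m$ inclusions stacks with different centres, so that the hole in each lies inside all the others. Each stack then reproduces the errors of the others (§6). The main analytic step is to split the error between the stacks with no loss of regularity (§3).

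The use of crossing rings to change topology is inspired by Sakai's example. We also use a Whittaker-type formula for harmonic functions, a regularizing change of variables as in [17], and an elementary form of the Toeplitz calculus of [8].

## 2. Setting

Write $B_r=B(0,r)$ and $S=\partial B_1$. After a translation and dilation, $\overline B_{10}$ lies in the given ball. All inclusions will lie in $B_2$. Sections 3–5 use only $\overline B_9\subset\Omega$, so they apply equally with any centre $c$, $|c|\le1$.

For prescribed voltages let $V=H^1_0(\Omega)$. For prescribed currents let $V=\{w\in H^1(\Omega):\int_{\partial\Omega}w=0\}$. Let $h_1,\dots,h_N$ be the harmonic functions with the given boundary data. By linearity we may assume that they are real and independent modulo constants, with $N\geq1$.

A *conductivity* is $\sigma=1+(k-1)\chi_E$ with $E$ a smooth open set. Solutions have the unique continuation property, since they are harmonic off $\partial E$ and Cauchy data pass across $\partial E$. If $g$ is harmonic on a ball containing $\overline E$, put $u_\sigma[g]=g+w$, where $w\in V$ and
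$$\int\sigma\nabla w\cdot\nabla\varphi=-\int(\sigma-1)\nabla g\cdot\nabla\varphi\qquad(\varphi\in V).$$
The physical solutions are $u_i=u_\sigma[h_i]$.

Let $G$ be the fundamental solution of $-\Delta$, and let $G_\sigma$ be the symmetric Green operator of $-\operatorname{div}\sigma\nabla$ on $V$. Then $u_\sigma[g]=g+G_1\mu$, where $\mu=-\Delta u_\sigma[g]$ is the *charge*.

For a compactly supported distribution $\mu$, let $[\mu]$ be its restriction to harmonic polynomials. It determines $G*\mu$ and $G_1\mu$ outside any ball in $\Omega$ containing the support. So it suffices to produce inclusions with the same **data**
$$\Phi(\sigma)=\big([-\Delta u_i]\big)_{i=1}^N .$$
The weak formulations give
$$[-\Delta u_{\sigma'}[h]](g)-[-\Delta u_\sigma[g]](h)=-\int(\sigma'-\sigma)\nabla u_{\sigma'}[h]\cdot\nabla u_\sigma[g].\tag{2.1}$$
Taking $\sigma'=\sigma$ shows that $b=\Phi(\sigma)$ is **reciprocal**: $b_i(1)=0$ and $b_i(h_l)=b_l(h_i)$ for all $i,l$.

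### Function spaces

Let $\mathcal H_n$ be the space of homogeneous harmonic polynomials of degree $n$, with the $L^2(S)$ norm. Put $d_n=\dim\mathcal H_n$ and $\langle n\rangle=n+1$, so that $d_n\asymp\langle n\rangle^{d-2}$. For $f=\sum f_n$ on $S$, set
$$\|f\|_s=\|f\|_{H^{s-1/2}(S)},\qquad |f|_s^2=\sum_n\frac{\langle n\rangle^{2s-1}}{d_n}\|f_n\|^2,\qquad f^\sharp(x)=\sum_n\frac{f_n(x)}{|x|^{2n+d-2}} .$$

Let $X$ be the Hilbert space of functionals $g\mapsto\int_Sfg$ with norm $|f|_{2d}$. Its dual consists of the harmonic functions in $B_1$ with
$$\|g\|_{X^*}^2=\sum d_n\langle n\rangle^{1-4d}\|g_n\|^2<\infty .$$
For $\xi\in X$, termwise differentiation shows that outside $\overline B_1$ each $\partial_a(G*\xi)$ has the form $f^\sharp$, with $|f|_{2d}\le C\|\xi\|_X$.

Define $X(B)$ for other balls by translation and dilation. Let $\mathcal R(B)\subset X(B)^N$ be the subspace of reciprocal tuples. We use two immediate facts.

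- If $G*\xi$ extends harmonically to the exterior of a smaller ball concentric with $B$, then $\xi\in X(B)$. Its norm is controlled by the gradient of the extension.
- If $B'\Subset B$ contains the centre of $B$, then $X(B')$ embeds densely in $X(B)$.

A harmonic function in an annulus is the sum of an *incoming* part, harmonic in the whole ball, and an *outgoing* part $G*\xi$.

### Stacks

Fix $J=4N+2d$. For $0<\eta\le1/20$ put
$$t_j=3^{j-J}\eta,\qquad r_j=e^{t_j}\qquad(1\le j\le J).$$
Thus $1<r_j^2<1.11$. Let $\mathcal A$ be the space of tuples $H=(H_1,\dots,H_J)$ with $|H_j|_{2d+1}<\infty$. For small real $H$, the equation
$$\log|x|=t_j+H_j^\sharp(x)$$
defines an analytic radial graph $\Gamma_j$ near $|x|=r_j$.

These surfaces separate space into layers $0,\dots,J$, numbered outwards. Let $\sigma_H$ equal $\sigma_j$ in layer $j$, where $\sigma_j=1$ for even $j$ and $\sigma_j=k$ for odd $j$. A *stack with a core* is a conductivity equal to $\sigma_H$ outside a compact subset of $B_{5/8}$.

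## 3. The splitting estimate

For $\nu\in S$ define a cardioid and a thin cone:
$$\mathcal C(\nu)=\{y:2|y|^2\le|y|+\nu\cdot y\},$$
$$K_\theta=\{r\omega:0\le r\le1+\theta,\ \omega\in S,\ |\omega-\nu|\le\theta\}.$$
The set $\mathcal C(\nu)$ lies in $\overline B_1$, contains the segment $[0,\nu]$, and meets $S$ only at $\nu$.

**Proposition 3.1.**

(i) *Let $\mathcal B$ be a finite family of open balls containing $\mathcal C(\nu)$. Choose $\theta$, then $\eta$, then a bound for $\|H\|_{\mathcal A}$, sufficiently small. If $u\in H^1(B_2)$ satisfies $\operatorname{div}(\sigma_H\nabla u)=0$ outside $\overline B_{5/8}\cup K_\theta$, then*
$$[-\Delta u]=\xi+\rho,\qquad \|\xi\|_X+\sum_{B\in\mathcal B}\|\rho\|_{X(B)}\le C\|u\|_{H^1(B_2)},$$
*with $C$ independent of $H$ and $u$.*

(ii) *Let $\eta$ and then $H$ be small, and suppose that the equation holds outside $\overline B_{5/8}$. Then $[-\Delta u]=\mathcal F(H)(u|_U)\in X$. Here $U$ is a fixed union of annuli away from the interfaces and the core, and $\mathcal F(H)$ is a bounded operator on the harmonic functions in $L^2(U)$ that depends analytically on $H$.*

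The proof moves each interface into $\mathbb C^d$. Dot products on $\mathbb C^d$ are bilinear.

### Complex rotations

Let
$$Z=\{\zeta\in\mathbb C^d:\zeta\cdot\zeta=0,\ \zeta\cdot\bar\zeta=\tfrac12\},$$
with its $O(d)$-invariant probability measure. Let $R_\zeta(\tau)$ multiply $\zeta$ by $e^\tau$ and $\bar\zeta$ by $e^{-\tau}$, and fix their orthogonal complement. This is a complex rotation, and it is real when $\tau$ is imaginary. Put $P_\zeta x=2(\zeta\cdot x)\bar\zeta$. Then
$$P_\zeta\big(e^tR_\zeta(t)\omega\big)=P_\zeta\omega .\tag{3.1}$$

Each $f_n\in\mathcal H_n$ is an orthogonal sum of components $f_{n,p}$, $|p|\le n$, depending on $\zeta$, with $f_{n,p}\circ R_\zeta(\tau)=e^{p\tau}f_{n,p}$. Counting monomials shows that the $p$-th eigenspace has dimension at most $C\langle n-|p|\rangle^{d}$. The eigenspace $p=-n$ is one-dimensional, and $f_{n,-n}=f_n\circ P_\zeta$.

By Schur's lemma, the average over $Z$ of a rank $r$ eigenprojection is $r/d_n$ times the identity. Hence
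$$\int_Z\|f_{n,p}\|^2d\zeta\le \frac{C\langle n-|p|\rangle^d}{d_n}\|f_n\|^2,\qquad \int_Z\|f_n\circ P_\zeta\|^2d\zeta=\frac{\|f_n\|^2}{d_n}.\tag{3.2}$$
For $n\ge1$, $d_n$ is a polynomial in $n$. Let $\mathcal D$ be that polynomial applied to the operator $x\cdot\nabla$. The same averaging gives
$$g(x)=\int_Z(\mathcal Dg)(P_\zeta x)\,d\zeta\tag{3.3}$$
for every harmonic polynomial with $g(0)=0$.

Every $w\in\mathbb C^d$ with $w\cdot w=1$ equals $R_\zeta(\tau(w))\omega$ for some $\zeta\in Z$ and $\omega\in S$, where $\sinh\tau(w)=|\operatorname{Im}w|$. Thus $|f_n(w)|\le C\langle n\rangle^de^{n\tau(w)}\|f_n\|$. Consequently a function harmonic in $r'<|x|<r''$ extends holomorphically to the points $e^tw$ near $S$ with
$$\log r'+\tau(w)<\operatorname{Re}t<\log r''-\tau(w).\tag{3.4}$$
Also $\tau(R_\zeta(t)\omega)\le|\operatorname{Re}t|$.

**Lemma 3.2.** *Fix $j$ and an integer $s\ge1$. Put*
$$M_s(f,\zeta)^2=\sum_{n,p}\langle n\rangle^{2s-1}e^{-(n-|p|)t_j/2}\|f_{n,p}\|^2 .$$
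*Then $\int_ZM_s^2\,d\zeta\le C|f|_s^2$ and $\sup_\zeta M_s\le C|f|_{s+d}$. For smooth $\psi:S\to[0,1]$ and complex $t$ with $|t-t_j|\le t_j/4$,*
$$\big\|\omega\mapsto f^\sharp\big(e^tR_\zeta(\psi(\omega)t)\omega\big)\big\|_s\le CM_s(f,\zeta).$$
*The constant is uniform for $\psi$ in bounded subsets of $C^\infty$. The function on the left, defined by its series, is holomorphic in $t$ and continuous in $\psi$ in this norm.*

*Proof.* The bounds for $M_s$ follow from (3.2) and orthogonality. For $0\le a\le1$ we have
$$f^\sharp(e^tR_\zeta(at)\omega)=\sum e^{-(n+d-2)t+pat}f_{n,p}(\omega).$$
The squared modulus of the coefficient is at most $e^{-(n-|p|)\operatorname{Re}t}e^{-n(1-a)\operatorname{Re}t}$. Integration in $a$ gains a factor $\langle n\rangle^{-1}$. So this function of $(a,\omega)$ has $H^s([0,1]\times S)$ norm at most $CM_s$. Take its trace on the graph $a=\psi(\omega)$. Holomorphy and continuity follow by approximation with finite sums. ∎

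### A single interface

Let $\iota:S\to\mathbb R^d$ be the inclusion, $z$ a nearby embedding, and $F$ a density on $S$. Let $\sigma$ equal $\sigma_{j-1}$ inside $z(S)$ and $\sigma_j$ outside. Solve
$$-\operatorname{div}(\sigma\nabla w)=z_*F\ \text{ in }\mathbb R^d,\qquad\nabla w\to0\text{ at infinity}.$$
Then $-\Delta w=z_*q$ for a density $q$. Write $q=\mathcal S(z)F$.

**Lemma 3.3.** *There is $\varepsilon_0(d,k)>0$ such that $\mathcal S$ extends holomorphically to complex maps with $\|z-\iota\|_{d+1}<\varepsilon_0$, and*
$$\|\mathcal S(z)F\|_d\le C\|F\|_d,\qquad\|\mathcal S(z)F\|_{2d}\le C\big(\|F\|_{2d}+\|z-\iota\|_{2d+1}\|F\|_d\big).$$
*Suppose that smooth families $z_\lambda$ in this ball and $F_\lambda$ satisfy*
$$\partial_\lambda z_\lambda=T_\lambda z_\lambda,\qquad\partial_\lambda F_\lambda=\operatorname{div}_S(F_\lambda T_\lambda)\tag{3.5}$$
*for smooth complex vector fields $T_\lambda$ on $S$. Then $\int_Sg(z_\lambda)\,\mathcal S(z_\lambda)F_\lambda$ is independent of $\lambda$ for every polynomial $g$.*

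*Proof.* Choose a linear extension operator $\mathcal E:H^{s-1/2}(S)\to H^s(\mathbb R^d)$, for $d+1\le s\le2d+1$, with supports in a fixed annulus. Put
$$\Xi=\mathrm{id}+\mathcal E(z-\iota),\qquad A=(\det D\Xi)\,D\Xi^{-1}D\Xi^{-T}.$$
For real $z$, the pulled-back solution satisfies
$$-\operatorname{div}(\sigma\nabla w)=F\delta_S+\operatorname{div}(\sigma(A-I)\nabla w),$$
where $\sigma$ now jumps across $S$. The density $q$ is the jump of $-\omega\cdot A\nabla w$.

Use these formulas for complex $z$ as well. By transmission regularity [19, Chapter 4], the problem with right side $F\delta_S+\operatorname{div}W$ maps $F\in H^{s-1/2}$ and piecewise $H^s$ fields $W$ supported in the annulus boundedly to piecewise $H^s$ gradients there. Since $A-I$ is small in the algebra $H^d$, a Neumann series gives holomorphy and the first bound. The second follows by applying
$$\|ab\|_{H^s}\le C(\|a\|_\infty\|b\|_{H^s}+\|a\|_{H^s}\|b\|_\infty)\tag{3.6}$$
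to each term of the series.

For real $z$, the quantity $\int g(z)\mathcal S(z)F$ is invariant under reparametrization. So its derivative in the direction $(Tz,\operatorname{div}_S(FT))$ vanishes for smooth real $z,F,T$. This identity is linear in $F$ and in $T$, and holomorphic in $z$. It therefore holds for complex $z,F,T$, which proves the last claim. ∎

### Proof of Proposition 3.1

We prove (i) first. Normalize $\|u\|_{H^1(B_2)}=1$. Below, "bounded" allows dependence on $\theta$ and $\eta$, but not on $u$, $H$ or $\zeta$.

**Step 1: the charges.** Take a smooth angular cutoff that vanishes for $|\omega-\nu|\le3\theta/2$ and equals 1 for $|\omega-\nu|\ge2\theta$. Let $q_j$ be the charge on $\Gamma_j$ multiplied by this cutoff. By local transmission regularity, $q_j$ is bounded in every $C^s$.

The remaining charge is a sum of distributions, bounded in $H^{-1}$, supported in $B_{2/3}$ and in $K_{2\theta}$. Call the corresponding functionals $\xi_0$ and $\rho_0$. They satisfy the required bounds.

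Put $O_j=\{\omega\in S:|\omega-\nu|>(3j-\frac12)\theta\}$. We show by induction on $j$ that
$$[q_j]=\xi_j+\rho_j,\qquad\rho_j(g)=\int(\mathcal Dg)(P_\zeta z')\,d\mathfrak m_j(\zeta,z').\tag{3.7}$$
Here $\xi_j$ is bounded in $X$ and $\mathfrak m_j$ is a bounded complex measure. On the support of $\mathfrak m_j$, the point $z'$ is within $O(\eta)$ of the real cap $|\omega-\nu|\le(3j+2)\theta$.

**Step 2: functionals of the form $\rho_j$.** We have
$$(y-P_\zeta z')\cdot(y-P_\zeta z')=(y\cdot y)(1-Q),\qquad Q=\frac{4(\zeta\cdot z')(\bar\zeta\cdot y)}{y\cdot y}.$$
So $G*\rho_j$ continues holomorphically from infinity, near the real domain, as long as $\operatorname{Re}Q<1$ on the support of $\mathfrak m_j$.

For real $a,b$, the number $\operatorname{Re}\,4(\zeta\cdot a)(\bar\zeta\cdot b)$ is the scalar product of their projections onto the plane spanned by $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$. For unit vectors, polarization bounds it by $|a+b|^2/4$. Therefore
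$$\operatorname{Re}\,4(\zeta\cdot a)(\bar\zeta\cdot b)\le\tfrac12(|a||b|+a\cdot b).\tag{3.8}$$

This has two consequences. First, shrink $B\in\mathcal B$ slightly so that it still contains $\mathcal C(\nu)$. Since $z'=\nu+O(\theta+\eta)$, (3.8) gives $\operatorname{Re}Q\le1-c$ for real $y$ outside the smaller ball. Hence $\rho_j$ is bounded in $X(B)$.

Second, $\operatorname{Re}Q\le1-\theta^2/16+O(\eta)$ if $y$ is within $O(\eta)$ of $O_{j+1}$, or if $y=r\omega$ with $r\ge1$ and $\omega\in O_{j+1}$. So $G*\rho_j$ is holomorphic near these points, with bounded derivatives. The same is clear for $G*\rho_0$ over $O_1$.

**Step 3: the incident field.** Assume (3.7) for indices below $j$. Near $\Gamma_j$ and over $O_j$, continuation along rays from infinity gives
$$I_j:=u-G*q_j=I_j^{\rm in}+\sum_{0\le i<j}G*\xi_i+\sum_{0\le i<j}G*\rho_i.\tag{3.9}$$
The term $I_j^{\rm in}$ is the sum of the potentials $G*q_i$, $i>j$, and of the function $u-G*(-\Delta u)$, which is harmonic in $B_2$. It is harmonic and bounded in $|x|<e^{2.9t_j}$.

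Let $z_0$ be the radial parametrization of $\Gamma_j$. Applying the single-interface operator $-\operatorname{div}\sigma\nabla$ to $G*q_j$ gives a density $F_0$, bounded in every $C^s$, with $q_j=\mathcal S(z_0)F_0$. On $O_j$, the transmission condition for $u$ says that
$$F_0=z_0^*\beta,\qquad\beta=(\sigma_j-\sigma_{j-1})\,{\star}\,dI_j .$$
The $(d-1)$-form $\beta$ is closed.

**Step 4: deformation.** Choose a smooth $\psi:S\to[0,1]$ that vanishes for $|\omega-\nu|\le3j\theta$ and equals 1 for $|\omega-\nu|\ge(3j+1)\theta$. For $\zeta\in Z$ and $0\le\lambda\le1$, define $t=t(\omega)$ and $z_\lambda$ by
$$z_\lambda(\omega)=e^tR_\zeta(\lambda\psi(\omega)t)\omega,\qquad t=t_j+H_j^\sharp(z_\lambda(\omega)).\tag{3.10}$$

Expand the last term in powers of $t-t_j$. Lemma 3.2 and Cauchy's estimates bound the coefficients. For small $H$, (3.10) is then a contraction for $t$ in $\|\cdot\|_{d+1}$, uniformly in $\zeta$ and $\lambda$. Applying (3.6) to the iterates gives
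$$\|t-t_j\|_{d+1}\le C\|H\|_{\mathcal A},\qquad\|t-t_j\|_{2d+1}\le CM_{2d+1}(H_j,\zeta).$$
Taking $\eta$ small in terms of $\theta$, and then $H$ small, ensures $\|z_\lambda-\iota\|_{d+1}<\varepsilon_0$ and $z_\lambda=\iota+O(\eta)$. Off the support of $\psi$ we have $z_\lambda=z_0$.

Define $F_\lambda=z_\lambda^*\beta$ on $O_j$ and $F_\lambda=F_0$ elsewhere. The first term of (3.9) is holomorphic on a fixed neighbourhood of the contours, by (3.4) and $2\operatorname{Re}t\le2.5t_j$. The last term is holomorphic there by Step 2. Lemma 3.2 applies to the gradient of the middle term.

Expanding in $t-t_j$ again and using (3.6), we obtain $\|F_\lambda\|_d\le C$ and
$$\|F_\lambda\|_{2d}\le C\Big(1+M_{2d+1}(H_j,\zeta)+\sum_{i<j}M_{2d}(\nabla G*\xi_i,\zeta)\Big).$$
By Lemmas 3.2 and 3.3, the density $q^\zeta=\mathcal S(z_1)F_1$ therefore satisfies
$$\int_Z\|q^\zeta\|_{2d}^2\,d\zeta\le C.\tag{3.11}$$

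For $\lambda<1$, all the functions involved are holomorphic near the contour, by (3.4). The contour lies in the smooth complex hypersurface $\frac12\log(z\cdot z)=t_j+H_j^\sharp(z)$. Being $C^1$-close to $\iota$, its tangent vectors span the complex tangent space of this hypersurface. Hence $\partial_\lambda z_\lambda=T_\lambda z_\lambda$ for a complex vector field supported in $\operatorname{supp}\psi$. Since $\beta$ is closed and holomorphic, Cartan's formula gives the second equation in (3.5).

Lemma 3.3 and continuity as $\lambda\to1$ now show that
$$\int_{\Gamma_j}p\,q_j=\int_Sp(z_1)\,q^\zeta\qquad\text{for every polynomial }p.$$
Apply this to $p=(\mathcal Dg)\circ P_\zeta$ and use (3.3). If $g(0)=0$, then
$$[q_j](g)=\int_Z\int_S(\mathcal Dg)(P_\zeta z_1)\,q^\zeta\,d\omega\,d\zeta .$$

**Step 5: splitting.** Take a smooth cutoff $\phi$, supported where $\psi=1$ and equal to 1 for $|\omega-\nu|\ge(3j+2)\theta$. Insert $1=\phi+(1-\phi)$ in the last integral. The part with $1-\phi$ defines $\rho_j$, which has the form (3.7).

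In the part with $\phi$, (3.1) gives $P_\zeta z_1=P_\zeta\omega$. By Cauchy–Schwarz, (3.2) and (3.11), this part is at most
$$\Big(\int_Z\|\phi q^\zeta\|_{2d}^2\Big)^{1/2}\Big(C\sum_nd_n^2\langle n\rangle^{1-4d}\int_Z\|g_n\circ P_\zeta\|^2\Big)^{1/2}\le C\|g\|_{X^*}.$$
After adding a bounded multiple of $g\mapsto g(0)$, it defines $\xi_j$. This completes the induction. Summing over $j$ proves (i).

For (ii), take all angular cutoffs equal to 1, so that no $\rho_j$ occurs. The functional $\xi_0$ is determined by the outgoing part of $u$ on $\frac23<|x|<\frac34$. The function $I_j^{\rm in}$ is the incoming part of $u$ on $e^{2.8t_j}<|x|<e^{2.9t_j}$. These annuli form $U$.

Given these inputs, the recursive formulas for $z_1,F_1,q^\zeta,\xi_j$ make sense for complex $H$, with the same bounds. Each $\xi_j$ is locally bounded and weakly holomorphic in $H$, hence holomorphic. ∎

Smooth motions of the interfaces, including those in the core, can be straightened by diffeomorphisms equal to the identity on $U$. So $u|_U$ depends smoothly on them. By (ii), **$\Phi$ is a $C^1$ map into $X^N$**, jointly in $H$, in the shape of the core, and in the incident fields.

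## 4. Linearization at a concentric stack

In this section $H=0$, and $u^{(j)}$ is the restriction of $u$ to layer $j$.

A mode of degree $n\ge1$ has the form $Y(x)(\alpha_j+\beta_j|x|^{-2n-d+2})$ in layer $j$, with $Y\in\mathcal H_n$. Put $n'=n+d-2$ and $\kappa_j=r_j^{n+n'}$. The transmission conditions are
$$(n\sigma_{j-1}+n'\sigma_j)\alpha_{j-1}=(n+n')\sigma_j\alpha_j+n'(\sigma_{j-1}-\sigma_j)\beta_{j-1}/\kappa_j,$$
$$(n\sigma_{j-1}+n'\sigma_j)\beta_j=(n+n')\sigma_{j-1}\beta_{j-1}+n(\sigma_j-\sigma_{j-1})\kappa_j\alpha_j .$$
By the energy identity they are uniquely solvable given $(\alpha_J,\beta_0)$. Since $\kappa_j/\kappa_{j+1}\to0$ as $n\to\infty$, substitution gives
$$|\alpha_{j-1}|\le C(|\alpha_J|+|\beta_0|/\kappa_j),\qquad|\beta_j|\le C(|\beta_0|+\kappa_j|\alpha_J|).\tag{4.1}$$
It also shows that each $\alpha_j$ has a nonzero limit when $(\alpha_J,\beta_0)=(1,0)$, and each $\beta_j$ has a nonzero limit when $(\alpha_J,\beta_0)=(0,1)$. We record two consequences.

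**(A)** If $u$ is an $H^1$ solution in $B_2\setminus\overline B_{5/8}$, then every $u^{(j)}$ extends harmonically to $\frac58<|x|<\frac85$. The extension is locally bounded by the norm of $u$.

**(B)** For any core, $u_\sigma[g]=v^0[g]+Kg$ in $B_2$. Here $v^0[g]$ is built from the modes with $(\alpha_J,\beta_0)=(1,0)$, the function $Kg$ is a solution outside the core, and
$$\|Kg_n\|_{H^1(B_2)}\le C(2/3)^n\|g_n\|.$$
To see this, cut off $v^0[g]-g$ in $8<|x|<9$ and apply the energy estimate to the errors there and in the core. In particular, $u_\sigma[g]$ is defined in $B_1$ for all $g\in X^*$.

By (A) and (3.4), we can define
$$a_j(u,\zeta)=\zeta\cdot\nabla u^{(j)}(\bar\zeta+r_j^2\zeta).$$
Call the configuration **nondegenerate** if the $J\times N$ matrix $(a_j(u_i,\zeta))$ is injective for every $\zeta\in Z$. This is an open condition.

For the stack with empty core, let $\mathcal V$ be the complex span of the multipole solutions $G_\sigma\partial^\gamma\delta_0$, $|\gamma|\ge1$.

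**Lemma 4.1.** *For each $\zeta$, the functionals $a_1(\cdot,\zeta),\dots,a_J(\cdot,\zeta)$ are linearly independent on $\mathcal V$.*

*Proof.* Take the element of $\mathcal V$ with singular part $Y|x|^{-2n-d+2}$, where $Y=(2\zeta\cdot x)^n$. By the cutoff argument in (B), it differs by $O(7^{-n})$ from the mode with $(\alpha_J,\beta_0)=(0,1)$.

On the line $z=\bar\zeta+s\zeta$ we have $Y=1$ and $z\cdot z=s$. Thus $a_j=n\,r_j^{-2n}(c_j+o(1))$ with $c_j\ne0$. These $J$ sequences have different exponential rates, so they are independent. ∎

Let $L=\partial_H\Phi|_{H=0}:\mathcal A\to X^N$. Differentiating (2.1) gives the classical shape derivative (compare [13]). With $v_i=u_\sigma[g_i]$, it reads
$$\langle LH,g\rangle=\sum_j(\sigma_j-\sigma_{j-1})\,r_j\int_{\Gamma_j}H_j^\sharp\sum_i\nabla u_i^{(j)}\cdot\nabla v_i^{(j-1)}.\tag{4.2}$$

**Lemma 4.2.** *At a nondegenerate configuration, $L$ has closed range of finite codimension.*

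*Proof.* We complexify. On $L^2(S)$, multiplication by $\omega_a$ is $A_a+A_a^*$, where, on $\mathcal H_n$,
$$A_a^*g=\frac{\partial_ag}{2n+d-2},\qquad A_ag=x_ag-|x|^2A_a^*g,$$
and $A_a^*1=0$. Comparing degrees in $\omega_a\omega_b=\omega_b\omega_a$ and $|\omega|^2=1$ shows that the $A_a$ commute, and that
$$\sum A_a^2=0,\qquad\sum(A_aA_a^*+A_a^*A_a)=I.$$
The explicit formulas give $\|[A_a^*,A_b]|_{\mathcal H_n}\|=O(1/n)$. So, modulo compact operators, the $A_a$ generate a commutative $C^*$-algebra. Each of its characters sends $A^*$ to some $\zeta\in Z$ and $A$ to $\bar\zeta$.

Fix $j$. Let $W$ and $W_j$ act on $\mathcal H_n$ as multiplication by $w_n=(\langle n\rangle^{4d-1}/d_n)^{1/2}$ and by $\langle n\rangle w_nr_j^n$ respectively. The operator $W$ identifies $L^2(S)$ with $X^*$. The operator $W_j$ identifies $L^2(S)$ with the dual of the space of traces $H_j^\sharp|_{\Gamma_j}$. For multiplication by $x_a=r_j\omega_a$ we have, modulo compacts,
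$$W_j^{-1}x_aW_j\equiv A_a+r_j^2A_a^*.$$

Multiplication by a spherical harmonic of degree $l$ changes degrees by at most $l$. Its conjugate by $W_j$ therefore has norm at most $C\langle l\rangle^Cr_j^l$ times its supremum. By (A), the spherical harmonic expansion of $W_j^{-1}(\partial_au_i^{(j)})W_j$ converges in operator norm. Its value at the character $\zeta$ is $\partial_au_i^{(j)}(\bar\zeta+r_j^2\zeta)$.

Next consider the map taking $f\in L^2(S)$ to $W_j^{-1}\big(\partial_au_\sigma[Wf]^{(j-1)}|_{\Gamma_j}\big)$. Modulo compacts it is a nonzero multiple of $A_a^*$, the multiple being independent of $a$. Indeed, $\alpha_{j-1}$ has a nonzero limit, $\beta_{j-1}/\kappa_j\to0$, and the contribution of $K$ is compact.

By (4.2), $L^*$ is thus a matrix whose value at $\zeta$ is $(c_j'a_j(u_i,\zeta))$, with constants $c_j'\neq0$. This matrix is injective at every character. So $L^*$ is left invertible modulo compacts, and it has closed range and finite-dimensional kernel. ∎

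We will obtain nondegeneracy by a standard dimension count. Let
$$\mathcal P=\{(c,\zeta)\in\mathbb C^N\times Z:|c|=1\},\qquad\dim\mathcal P=2N+2d-4<J-N.$$

**(T)** Suppose that the $u_i$ depend in a $C^1$ way on a parameter $\tau$ in an open subset of $\mathbb R^P$. Suppose that the $\tau$-derivative of $\big(a_j(\sum c_iu_i,\zeta)\big)_j$ has real rank greater than $\dim\mathcal P$ everywhere. Then almost every $\tau$ is nondegenerate.

Indeed, the zero set in the variables $(\tau,c,\zeta)$ is locally contained in $C^1$ manifolds of dimension less than $P$. Its projection to $\mathbb R^P$ is therefore null.

## 5. An inclusion with adjustable data and volume

For an ellipsoid $E$ of unit volume centred at 0, the polarization matrix in principal axes is
$$M_E=(k-1)\operatorname{diag}\big((1+(k-1)n_a)^{-1}\big).$$
The depolarization factors $n_a>0$ sum to 1, and they are all equal only for a ball [6].

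The differences $M_E-M_{E'}$ span all symmetric matrices. Indeed, rotations of a non-scalar $M_E$ give the traceless matrices, by irreducibility, and $\operatorname{tr}M_E$ is nonconstant, by strict convexity.

**Lemma 5.1.** *Let $\sigma=1$ near distinct points $y_1,\dots,y_P$. Form $\sigma_\tau$ by adding the inclusions $y_a+\tau_a^{1/d}E_a$. Away from these points, $u_{\sigma_\tau}[g]-u_\sigma[g]$ is $C^1$ in small $\tau\in[0,\infty)^P$, with values in $H^1$. This holds in operator norm, as a linear function of $u=u_\sigma[g]$ restricted to small balls about the $y_a$. The $\tau_a$-derivative at $0$ is*
$$-M_{E_a}\nabla u(y_a)\cdot\nabla_yG_\sigma(\cdot,y_a).$$

*Proof.* Put $s_a=\tau_a^{1/d}$ and $p_a(x)=(k-1)\nabla u_{\sigma_\tau}[g](y_a+s_ax)$ on $E_a$. Green's representation gives
$$\big((k-1)^{-1}+\mathcal N_a\big)p_a=\nabla u(y_a+s_a\,\cdot)+\sum_b\tau_bK_{ab}(s_a,s_b)p_b .$$
The operators $K_{ab}$ are analytic in $(s_a,s_b)$. The operator $\mathcal N_a$ is the compression of $\nabla\Delta^{-1}\operatorname{div}$ to $L^2(E_a)$. Since $0\le\mathcal N_a\le I$, the operator on the left is invertible.

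Treat $s$ and $\tau$ as independent variables. Then $p$ is analytic in $(s,\tau)$, and so is the exterior perturbation
$$-\sum_b\tau_b\int_{E_b}p_b(x)\cdot\nabla_yG_\sigma(\cdot,y_b+s_bx)\,dx.$$
This expression is independent of $s_b$ when $\tau_b=0$, so its $s_b$-derivative is $O(\tau_b)$. Substituting $s_b=\tau_b^{1/d}$ therefore gives a $C^1$ function. At $s=\tau=0$ we have $\int p_a=M_{E_a}\nabla u(y_a)$. ∎

**Proposition 5.2.** *Fix a small $\eta$. There is a core consisting of finitely many ellipsoids with disjoint closures and volumes $\tau^0$, such that*
$$(H,\tau)\longmapsto(\Phi,\ \text{total volume of the inclusion})\in\mathcal R(B_1)\times\mathbb R$$
*has surjective derivative at $(0,\tau^0)$.*

*Proof.* Write $\odot$ for the symmetric tensor product. Note that $a\odot b=0$ implies $a=0$ or $b=0$.

**Step 1: a nondegenerate core exists.** Start with the empty core. Fix $(c,\zeta)\in\mathcal P$ and put $u_c=\sum c_iu_i$. By unique continuation, $u_c$ is nonconstant in $B_{5/8}$.

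Suppose that $\sum\lambda_ja_j(\cdot,\zeta)$ annihilates all the derivatives of $u_c$ given by Lemma 5.1, for all positions and ellipsoids. Then the harmonic function
$$\varphi(y)=\sum\lambda_ja_j(G_\sigma(\cdot,y),\zeta)$$
satisfies $\nabla u_c\odot\nabla\varphi=0$ in $B_{5/8}$, so it is constant. Differentiating at $y=0$ and using Lemma 4.1 gives $\lambda=0$.

So finitely many ellipsoids give real rank at least $J$ at $(c,\zeta)$. By compactness, one finite family does so on all of $\mathcal P$. We may move their centres slightly to make them distinct. Now (T) gives a nondegenerate core with small positive volumes.

**Step 2: minimizing the obstruction.** For a core of ellipsoids, let $O$ be $B_{5/8}$ minus their closures. This set is connected. For $g\in(X^*)^N$ put $v_i=u_\sigma[g_i]$ and
$$\Sigma(g)=\sum_i\nabla u_i\odot\nabla v_i,\qquad\mathcal W=\{g:L^*g=0,\ \Sigma(g)=0\text{ on }O\}.$$
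By Lemma 4.2, we can choose a nondegenerate core for which $\dim\mathcal W$ is finite and minimal. We will show that $\mathcal W$ then annihilates $\mathcal R(B_1)$.

Fix $y\in O$ and add an ellipsoid of shape $E$ and small volume $\tau$ at $y$. Since $\ker L^*$ is finite-dimensional, there are finitely many points $x_a\in O\setminus\{y\}$ such that
$$\mathcal T_\tau g=\big(L_\tau^*g,\ (\Sigma_\tau(g)(x_a))_a\big)$$
has kernel $\mathcal W$ and closed range at $\tau=0$. Lemma 5.1 and the multiplier bounds in the proof of Lemma 4.2 give $\|\mathcal T_\tau-\mathcal T_0\|=O(\tau)$.

Thus every $g\in\mathcal W_\tau$ is within $O(\tau)\|g\|$ of $\mathcal W$. The orthogonal projection $\mathcal W_\tau\to\mathcal W$ is injective, and by minimality it is onto. So for each $g\in\mathcal W$ there is $g_\tau\in\mathcal W_\tau$ with $g_\tau-g=O(\tau)$.

Let $g'$ be a weak limit of $(g_\tau-g)/\tau$ along a sequence $\tau\to0$. Divide $\Sigma_\tau(g_\tau)-\Sigma(g)=0$ by $\tau$ and pass to the limit. On $O\setminus\{y\}$ this gives
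$$\sum_i(\nabla\dot u_i\odot\nabla v_i+\nabla u_i\odot\nabla\dot v_i)=-\Sigma(g'),$$
where the dots denote the derivatives in Lemma 5.1. The right side is analytic at $y$, and so is the regular part of $G_\sigma$. Hence
$$\sum_{a,b}(M_E)_{ab}\,\nabla\partial_aG(x-y)\odot\nabla w_b(x),\qquad w_b=\sum_i\big(\partial_bu_i(y)\,v_i+\partial_bv_i(y)\,u_i\big),$$
extends analytically across $x=y$.

By linearity we may replace $M_E$ by $e_b\otimes e_b$. Use coordinates centred at $y$ and contract with $x\otimes x$. It follows that $x_b|x|^{-d}\,(x\cdot\nabla w_b)$ is analytic at 0.

If $w_b$ were nonconstant, its first nonconstant homogeneous term $p$ would satisfy $x_bp=|x|^dq$ for a polynomial $q$. For odd $d$ this is impossible because $|x|$ is not rational. For even $d$ it makes the nonzero harmonic polynomial $p$ divisible by $|x|^2$, which is also impossible. So $w_b$ is constant. Since $y$ was arbitrary,
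$$\sum_i\big(\partial_bu_i(y)\nabla v_i(x)+\partial_bv_i(y)\nabla u_i(x)\big)=0\qquad(x,y\in O,\ 1\le b\le d).$$

The vectors $(\partial_bu_i(y))_i$ span $\mathbb R^N$, because the $u_i$ are independent modulo constants on $O$. Hence $v_i=\sum_lc_{il}u_l+c_i$ on $O$. Substituting back shows that $(c_{il})$ is antisymmetric.

Put $\tilde g=g_i-\sum_lc_{il}h_l-c_i$. Then $u_\sigma[\tilde g]=0$ in $B_1$, so $v^0[\tilde g]=-K\tilde g$ there. By (A), and because $\alpha_0$ has a nonzero limit, $\tilde g$ is harmonic in $B_{8/5}$. Thus $u_\sigma[\tilde g]$ is an ordinary solution in that ball, and it vanishes by unique continuation. Its charge is zero, so $\tilde g=0$.

We have shown that $g_i=\sum_lc_{il}h_l+c_i$ with $(c_{il})$ antisymmetric. Such a tuple annihilates $\mathcal R(B_1)$.

**Step 3: surjectivity.** Consider the span of the $H$-derivatives of the pair (data, volume), together with the derivatives obtained by adding a new ellipsoid anywhere in $O$. This span contains a closed subspace of finite codimension, so it is closed.

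Suppose that $(g,\lambda)$ annihilates it. By (2.1), $M_E:\Sigma(g)(y)=\lambda$ for all $E$ and all $y\in O$. Hence $\Sigma(g)=0$ and $\lambda=0$, and then $L^*g=0$. By Step 2, the span is all of $\mathcal R(B_1)\times\mathbb R$.

Finitely many new ellipsoids, with distinct centres, suffice. Insert them with small positive volumes. The derivative changes little in norm, by Lemma 5.1, so it remains surjective. ∎

## 6. Proof of the theorem

### Geometry

Choose distinct unit vectors $\nu_1,\dots,\nu_m$. Put $c_\ell=-\delta\nu_\ell$ and $B^\ell=B(c_\ell,1)$. For small $\delta\le1/40$,
$$c_\ell+\mathcal C(\nu_\ell)\subset B^{\ell'}\qquad(\ell'\ne\ell).$$
This holds because $\mathcal C(\nu_\ell)$ touches $S$ only at $\nu_\ell$, and $\nu_\ell\cdot(\nu_\ell-\nu_{\ell'})>0$.

Fix $\theta$ so that Proposition 3.1(i) applies at each centre $c_\ell$, with direction $\nu_\ell$ and the balls $B^{\ell'}$, $\ell'\ne\ell$.

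Let $Y$ be a finite-dimensional complement of $\mathcal R(B_{1/3})$ in $X(B_{1/3})^N$. By density, it also complements $\mathcal R(B)$ in $X(B)^N$ for $B=B_{1/2}$ and for $B=B^\ell$. Let $\pi$ denote the projection onto reciprocal tuples along $Y$.

### Step 1: equal data, with cavities

Apply Proposition 5.2 at half scale. This gives an *inner inclusion* in $B_{0.55}$, with volume $V_0$ and data $b^0\in\mathcal R(B_{1/2})$. By (A), the potential of $b^0$ is harmonic outside $\overline B_{5/16}$. So $b^0\in\mathcal R(B_{1/3})$.

The inner inclusion has the following property.

> **(O)** Let $(\tilde h,\tilde b,\tilde V)$ be close to $(h,b^0,V_0)$, where $\tilde h$ is a harmonic tuple in $L^2(B_{3/2})$ and $\tilde b\in X(B_{1/2})^N$ is reciprocal with respect to $\tilde h$. Then some nearby inner inclusion has volume $\tilde V$ and has data $\tilde b$ for the incident fields $\tilde h$. Its parameters are $C^1$ functions of $(\tilde h,\tilde b,\tilde V)$.

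Indeed, the implicit function theorem solves the volume equation together with $\pi(\Phi-\tilde b)=0$. The residual lies in $Y$ and is reciprocal with respect to $\tilde h$. Only $0$ has this property when $\tilde h=h$. Since $Y$ is finite-dimensional, the same is true for nearby $\tilde h$.

Now put an *outer* concentric stack about $c_\ell$, with a new and much smaller parameter $\eta$. For $b\in\mathcal R(B_{1/3})$ near $b^0$, prescribe the exterior fields $U_i=h_i+G_1b_i$. They are harmonic in $0.36\le|x-c_\ell|\le9$. Continue them inwards through the outer stack, mode by mode, and call the resulting fields in layer 0 $\tilde U_i$.

In the variable $t=\log|x-c_\ell|$, the pair $(\langle n\rangle u,\sigma\partial_tu)$ for mode $n$ solves a linear system with coefficients $O(\langle n\rangle)$. These differ from the coefficients of the homogeneous medium only on an interval of length at most $\eta$. By Gronwall's inequality, the mode $n$ Cauchy data of $\tilde U-U$ on $\partial B^\ell$ are $O(\eta\langle n\rangle e^{Cn\eta}0.4^n)$. Therefore
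$$\tilde U-U=O(\eta)\quad\text{on }0.45\le|x-c_\ell|\le2,$$
uniformly for bounded $b$.

Write $\tilde U=\tilde h+G_1\tilde b$, where $G*\tilde b$ is the outgoing part of $\tilde U$. Then $(\tilde h,\tilde b)$ is affine in $b$, and equals $(h,b)+O(\eta)$ in the norms of (O).

By Green's formula, reciprocity is equivalent to the vanishing of the integrals $\int\sigma\partial_rU_i$ and $\int\sigma(U_i\partial_rU_l-U_l\partial_rU_i)$ over a sphere. These integrals are conserved across the stack. Hence $\tilde b$ is reciprocal with respect to $\tilde h$.

Fix a small $v>0$ and a small ball of tuples $b$ about $b^0$. Then fix $\eta$ so small that Proposition 3.1 applies, the outer shells have volume less than $v/4$, and (O) applies with $\tilde V=V_0+\ell v$ for every $\ell$.

The inner solution supplied by (O) equals $\tilde U$ between the inner inclusion and the outer stack. So it joins the layer solutions to form a solution in $\Omega$ with exterior field $U$. We have obtained a stack with a core, centred at $c_\ell$, whose data are exactly $b$.

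### Step 2: a common regular value

We claim that $b$ can be chosen so that all $m$ outer stacks are nondegenerate. The fields in their layers are continuous affine functions of $b$. So it suffices to prove density for each $\ell$ separately.

Let $w$ be a real element of the space $\mathcal V$ of the $\ell$-th outer stack. For large $n$ its modes have $\beta_0=0$ and $\alpha_J=O(8^{-n})$. By (4.1), $[-\Delta w]\in X(B_{1/3})$. Its total charge is zero.

If also $[-\Delta w](h_l)=0$ for $l=1,\dots,N$, we may add $[-\Delta w]$ to any one component $b_i$ without losing reciprocity. This adds $w$ to $u_i$ in the outer layers.

Given $(c,\zeta)\in\mathcal P$, choose $i$ with $c_i\neq0$. By Lemma 4.1, these variations have rank at least $J-N>\dim\mathcal P$. Compactness and (T) prove density. Fix a tuple $b^*$ that works for every $\ell$.

Keep the core associated with $b$, and deform the outer interfaces by $H$. The resulting data $\Phi_\ell(H,b)\in\mathcal R(B^\ell)$ are $C^1$ in $(H,b)$, and $\Phi_\ell(0,b)=b$.

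At $(0,b^*)$, the $H$-derivative has closed range of finite codimension, by Lemma 4.2. The $b$-derivative has dense range. So the full derivative has a bounded right inverse $Q_\ell$ whose $b$-component has finite rank.

For small $y\in\mathcal R(B^\ell)$, let $E_\ell(y)$ be the inclusion with parameters $(0,b^*)+Q_\ell y$. Writing $\Phi(E)$ for the data of an inclusion $E$, we have
$$\Phi(E_\ell(y))=b^*+y+o(\|y\|)\quad\text{in }X(B^\ell)^N.\tag{6.1}$$

If $y_n\rightharpoonup y$ in a small ball, then the interfaces converge in $C^\infty$. This is because the core depends on finitely many coordinates of $y$, and the outer interfaces lie strictly outside $\overline{B^\ell}$.

### Step 3: drilling and joining

Let $\mathcal K_\ell=c_\ell+(\overline B_{5/8}\cup K_\theta)$, where the cone has direction $\nu_\ell$. The set $E_\ell(0)$ is a finite union of shells and ellipsoids with disjoint closures.

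Drill a thin hole through each shell, inside the interior of $\mathcal K_\ell$, and round the corners. Every component is now a smooth ball, and each meets the connected interior of $\mathcal K_\ell$.

While more than one component remains, choose an arc in that interior that joins two different components and otherwise avoids the set. Thicken it to a thin tube and round the corners. A boundary connected sum of two balls is a ball, so the process ends with a single smooth ball $D_\ell(0)$. It differs from $E_\ell(0)$ only in $\mathcal K_\ell$, on a set of measure as small as we wish.

Choose diffeomorphisms $\Psi_y$ carrying $E_\ell(0)$ to $E_\ell(y)$. We take them radial near the outer stack, and equal to the identity away from the stack and the core. They preserve $\mathcal K_\ell$, and can be chosen continuous from the weak topology of $y$ to $C^1$. Put $D_\ell(y)=\Psi_y(D_\ell(0))$.

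Let $w_i$ be the difference of the $i$-th solutions for $D_\ell(y)$ and $E_\ell(y)$. It solves the stack equation outside $\mathcal K_\ell$. The solutions for $E_\ell(y)$ have uniformly bounded gradients in $B_2$. So the energy estimate gives
$$\|w_i\|_{H^1(\Omega)}\le C\,|D_\ell(y)\,\triangle\,E_\ell(y)|^{1/2}.\tag{6.2}$$

Let $\gamma=1/(m\max_\ell\|\pi\|_{X(B^\ell)^N})$. Choose $\varrho>0$ so that the remainder in (6.1) is at most $\gamma\varrho/2$ for $\|y\|\le\varrho$. Then make the holes and tubes sufficiently thin. By (6.2) and Proposition 3.1(i), for every $\|y\|\le\varrho$ there is a decomposition
$$\Phi(D_\ell(y))=b^*+y+\xi_\ell+\rho_\ell\tag{6.3}$$
with
$$\|\xi_\ell\|_{X(B^\ell)^N}\le\gamma\varrho,\qquad\|\rho_\ell\|_{X(B^{\ell'})^N}\le\gamma\varrho\quad(\ell'\ne\ell).\tag{6.4}$$
The same choices can be made to ensure
$$\big||D_\ell(y)|-V_0-\ell v\big|<v/2.\tag{6.5}$$

### Step 4: mutual correction

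Let $\mathcal Y$ be the product of the closed balls of radius $\varrho$ in the spaces $\mathcal R(B^\ell)$. In the weak topology it is convex, compact and metrizable.

For $y=(y_1,\dots,y_m)\in\mathcal Y$, let $\mathcal G(y)$ be the set of all tuples
$$\Big(\pi\Big(\sum_{\ell'\ne\ell}\rho_{\ell'}-\xi_\ell\Big)\Big)_{\ell=1}^m,$$
where each $(\xi_\ell,\rho_\ell)$ satisfies (6.3) and (6.4) at $y_\ell$. This set is nonempty and convex. It lies in $\mathcal Y$ by the choice of $\gamma$.

The graph of $\mathcal G$ is weakly closed. Indeed, along a weakly convergent sequence of parameters, the data $\Phi(D_\ell(y_\ell))$ converge on every harmonic polynomial. The bounded sequences $\xi_\ell$ and $\rho_\ell$ have weakly convergent subsequences in the spaces of (6.4), and their limits satisfy (6.3) and (6.4).

The Kakutani–Fan–Glicksberg theorem [11] states that a set-valued self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point, provided it has closed graph and nonempty convex values. Take $y\in\mathcal G(y)$ and put $D_\ell=D_\ell(y_\ell)$. Then
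$$y_\ell+\xi_\ell-\sum_{\ell'\ne\ell}\rho_{\ell'}\in Y.$$
By (6.3),
$$\Phi(D_\ell)\in b^*+\sum_{\ell'=1}^m\rho_{\ell'}+Y\qquad\text{for every }\ell .$$

The differences $\Phi(D_\ell)-\Phi(D_{\ell'})$ therefore lie in $Y$. They are also reciprocal, so they vanish. Hence, for each input, the $m$ solutions coincide in $\Omega\setminus\overline B_2$ and have the same Cauchy data on $\partial\Omega$.

Each $\overline{D_\ell}$ is a smooth closed ball, and the volumes are strictly increasing by (6.5). Both choices of $V$ were allowed throughout, so the proof covers prescribed voltages and prescribed currents. ∎
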